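\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand\F{{\mathbb F}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\N{{\mathbb N}}
\newcommand\R{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\KK{{\mathbb K}}
\newcommand\bx{{\mathbf x}}
\newcommand\bs{{\mathbf s}}
\newcommand\be{{\mathbf e}}
\newcommand\bw{{\mathbf w}}
\newcommand\bv{{\mathbf v}}
\newcommand\bff{{\mathbf f}}
\newcommand\bg{{\mathbf g}}
\newcommand\bchi{{\boldsymbol\chi}}
\newcommand\brho{{\boldsymbol\rho}}
\newcommand\cM{{\mathcal M}}
\newcommand\cB{{\mathcal B}}
\newcommand\cS{{\mathcal S}}
\newcommand\cV{{\mathcal V}}
\newcommand\cX{{\mathcal X}}
\newcommand\wt{\operatorname{wt}}

\begin{document}

\title{On the joint universality of $p$-adic $L$-functions}
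\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix a prime $p$ and even Dirichlet characters of the first kind $\theta_1,\ldots,\theta_r$, whose reductions are pairwise non-conjugate over $\F_p$. Let $f(T,\theta_i)$ be the Iwasawa series of the $p$-adic $L$-function of $\theta_i$. We prove that the tails of the series $\frac12 f(T,\theta_i)$ are jointly dense in $\prod_i\Z_p[\theta_i][[T]]$. In other words, every finite array of residues modulo $p^m$ occurs infinitely often among their coefficients. A more general form of this theorem contains the linear independence theorem of Angl\`es and Ranieri. It establishes, for every $p$, a qualitative form of the randomness hypothesis of Ferrero and Washington. The main tool is multiple recurrence.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $p$ be any prime, and put $q=p$ if $p$ is odd and $q=4$ if $p=2$. Denote by $\omega$ the Teichm\"uller character and fix a topological generator $\kappa$ of $1+q\Z_p$. We consider even characters of the first kind
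\[
\theta_i=\chi_i\,\omega^{\delta_i+1}\qquad(1\le i\le r),
\]
where $\chi_i$ is primitive, of conductor $d_i$ prime to $p$. Let $D$ be the least common multiple of the $d_i$ and let $\pi$ be a uniformizer of $\Q_p(\theta_1,\ldots,\theta_r)$. The reductions of the $\theta_i$ modulo $\pi$ are regarded as characters $(\Z/qD\Z)^\ast\to\overline{\F}_p^{\,\ast}$. We call $\theta_i$ and $\theta_j$ \emph{conjugate modulo $\pi$} if their reductions differ by a power of Frobenius.

The Iwasawa series $f(T,\theta)$ is defined by $f(\kappa^s-1,\theta)=L_p(s,\theta)$ (see \cite[\S7.2]{Wa}). If $\theta\ne1$, then $\frac12f(T,\theta)\in\Z_p[\theta][[T]]$. If $\theta=1$ there is a simple pole at $T=\kappa-1$, and $\frac12(1+T-\kappa)f(T,1)\in\Z_p[[T]]$. We write $a_k(F)$ for the coefficient of $T^k$ in $F$, after removing the polar part at $\kappa-1$ if there is one. A bar denotes reduction modulo $\pi$.

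Let $A\subseteq\overline{\F}_p[[T]]$ be the ring of pseudo-polynomials, that is, the $\overline{\F}_p$-span of the $(1+T)^c$ with $c\in\Z_p$. Let $\Omega$ be its field of fractions. Suppose for a moment that $p$ is odd. Ferrero and Washington \cite{FW} proved that $\overline{f(T,\theta)}\ne0$, Sinnott \cite{Si} that it is not rational, and Angl\`es \cite{An} that it does not lie in $\Omega$. Angl\`es asked whether it can be algebraic, and Sun \cite{Su} deduced its transcendence from Borel's conjecture on the normality of irrational algebraic $p$-adic integers. For several characters, Angl\`es and Ranieri \cite{AR} proved that $1$ and the $\overline{f(T,\theta_i)}$ are linearly independent over $\Omega$, provided that the $d_i$ are equal and the $\theta_i$ are distinct modulo $\pi$.

The last theorem excludes linear recurrences among the coefficients of the series $(1+T)^c\,\overline{f(T,\theta_i)}$. We shall show that their finite blocks obey no unexpected constraint of any kind, linear or not, modulo any power of $p$.

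\begin{teo}\label{teo:1}
Suppose that $\theta_1,\ldots,\theta_r$ are pairwise non-conjugate modulo $\pi$. Let $m,L\ge1$ and let $\alpha_{i,j}\in\Z_p[\theta_i]$ be arbitrary. Then there are infinitely many $k$ such that
\[
a_{k+j}\bigl(\tfrac12f(T,\theta_i)\bigr)\equiv\alpha_{i,j}\pmod{p^m}\qquad(1\le i\le r,\ 0\le j<L).
\]
\end{teo}

Thus every element of $\prod_i\Z_p[\theta_i][[T]]$ is a limit of simultaneous shifts of the series $\frac12f(T,\theta_i)$. We borrow the name \emph{joint universality} from Voronin's theorem on complex $L$-functions \cite{Vo}. Here the shift of coefficients replaces vertical translation.

Some hypothesis is needed in Theorem~\ref{teo:1}, since conjugate characters have conjugate series. The following more general statement takes this into account and also allows the factors $(1+T)^c$. Let $R\subseteq\prod_i\Z_p[\theta_i]$ be the $\Z_p$-algebra spanned by the vectors $(\theta_1(a),\ldots,\theta_r(a))$ with $a$ prime to $pD$, and put
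\[
\bff=\tfrac12\bigl(f(T,\theta_1),\ldots,f(T,\theta_r)\bigr).
\]

\begin{teo}\label{teo:2}
Suppose that $d_i=d_j$ whenever $\theta_i$ and $\theta_j$ are conjugate modulo $\pi$. Let $C\subset\Z_p$ be a finite set whose elements are distinct modulo $\Z$. Then all the coefficients $a_k((1+T)^c\bff)$ lie in $R$. Conversely, for all $m,L\ge1$ and all $\alpha_{c,j}\in R$, there are infinitely many $k$ such that
\[
a_{k+j}\bigl((1+T)^c\,\bff\bigr)\equiv\alpha_{c,j}\pmod{p^mR}\qquad(c\in C,\ 0\le j<L).
\]
\end{teo}

When the $d_i$ are equal, as in \cite{AR}, there is no condition on the characters. The condition on $C$ is clearly necessary. The theorem of \cite{AR} is recovered in the following stronger form.

\begin{cor}\label{cor:1}
In the situation of Theorem~\ref{teo:2}, suppose that the $\theta_i$ are distinct modulo $\pi$, and let $g_1,\ldots,g_r\in A$ be not all zero. Then, for every $L$, the coefficients of
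\[
h=\sum_{i=1}^r g_i\cdot\overline{\tfrac12f(T,\theta_i)}
\]
contain at least $p^L$ different blocks of length $L$. Consequently $h$ is neither a pseudo-polynomial nor algebraic over $\overline{\F}_p(T)$, and $1$ and the $\overline{\frac12f(T,\theta_i)}$ are linearly independent over $\Omega$.
\end{cor}

The main ingredient of the proof is the topological form of van der Waerden's theorem, due to Furstenberg and Weiss.

\begin{pro}[\cite{FuW}, {\cite[Theorem 2.6]{Fu}}]\label{pro:rec}
Let $X$ be a non-empty compact metric space, let $U\colon X\to X$ be continuous and let $M\ge1$. There exist $z\in X$ and a sequence of integers $t\to\infty$ along which $U^{at}z\to z$ for all $a=1,\ldots,M$.
\end{pro}

The proof runs as follows. In Section~\ref{sec:prel} we introduce step functions on $\Q_p$. They will express the coefficients of index close to $p^n$ in terms of the digits of numbers such as $\eta\kappa^x$, with $\eta$ a root of unity. The use of such digits, and of density in a torus, goes back to \cite{FW}; see also \cite{Su}, and \cite{LP} for a dynamical treatment. The separation of multipliers according to their classes modulo $\Q^\ast$ is Sinnott's \cite{Si}.

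Section~\ref{sec:symbol} contains the new argument. We take $x$ to be a sum of powers of $p$ and expand $\kappa^x$ by the exponential series. The digits of the resulting terms are unknown. However, Proposition~\ref{pro:rec} lets us switch some chosen terms on and off while all the others stay almost fixed. This use of Ramsey theory resembles that of Chandra, Furst and Lipton \cite{CFL} in communication complexity. In Section~\ref{sec:iwasawa} we apply the result to the Iwasawa series.

Finally we compare Theorem~\ref{teo:1} with the hypothesis of Ferrero and Washington (see \cite{La} and \cite{AR}), according to which the coefficients of the series $f(T,\omega^{2i})$ behave modulo $p$ like independent uniform random variables. For a fixed $p$ this predicts that every finite array of residues occurs infinitely often, which Theorem~\ref{teo:1} proves. It also predicts the frequency of each array. We do not prove this, since the indices that we construct are very sparse. Nor do we obtain the algebraic independence of the series themselves, or any information on their first coefficients.

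\section{Preliminaries}\label{sec:prel}

Put $Y=1+T$, $\ell=\log_p\kappa$ and $\TT=\R/\Z$. We write $v_p$ and $|\cdot|_p$ for the $p$-adic valuation and absolute value. For $y\in\Q_p$, let $\{y\}$ be the element of $\Z[1/p]\cap[0,1)$ congruent to $y$ modulo $\Z_p$. The map $y\mapsto\{y\}$ is a homomorphism $\Q_p\to\TT$, and the order of $\{y\}$ is $\max(1,|y|_p)$.

Let $G$ be a finite abelian $p$-group. A \emph{step function on $\TT$} is a map $s\colon\TT\to G$ which is locally constant outside a finite subset of $\Q/\Z$. Its \emph{jump} at $t$ is $s(t^+)-s(t^-)$. A \emph{step function on $\Q_p$} is a map of the form
\begin{equation}\label{eq:pres}
S(y)=\sum_{j=1}^J s_j(\{b_jy\}),
\end{equation}
where $J\ge1$, $b_j\in\Q_p^\ast$, and $s_j$ is a step function on $\TT$, with finite exceptional set $E_j\subset\Q/\Z$. This class is stable under sums and under substitutions $y\mapsto by+b'$ with $b\ne0$. Each $S$ is invariant under translation by some open subgroup of $\Q_p$.

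We call the presentation (\ref{eq:pres}) \emph{reduced} if the $b_j$ are distinct modulo $\Q^\ast$. A reduced presentation always exists: we write the $b_j$ of one class as $N_jb$ with $N_j\in\Z$, and replace the corresponding $s_j$ by $\sum_js_j(N_jt)$. Given a reduced presentation, define
\[
\iota\colon\Q_p\to\TT^J,\qquad \iota(y)=(\{b_jy\})_j,
\]
and let $\KK$ be the closure of $\iota(\Q_p)$. For $z\in\KK$ put $\widetilde S(z)=\sum_js_j(z_j)$, so that $S=\widetilde S\circ\iota$. We call $z$ \emph{regular} if $z_j\notin E_j$ for all $j$. The regular points form an open set on which $\widetilde S$ is locally constant.

Let $\cV(S)$ be the set of values that $S(y)$ takes for arbitrarily large $|y|_p$. Let $H(S)$ be the subgroup of $G$ generated by the differences of elements of $\cV(S)$.

\begin{lem}\label{lem:step}
For every reduced presentation of $S$ we have:
\begin{enumerate}
\item $\cV(S)$ is the set of values of $\widetilde S$ at the regular points.
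\item $H(S)$ is generated by the jumps of $s_1,\ldots,s_J$.
\item There is an integer $W\ge0$ such that $\iota(p^W\Z_p)=0$ and, for every $z\in\KK$, the set $\widetilde S(z+\iota(p^{-W}\Z_p))$ contains $\cV(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
The annihilator of $\KK$ in $\Z^J$ is $\{(n_j):\sum n_jb_j=0\}$, and the quotient of $\Z^J$ by it is torsion-free. So $\KK$ is the image of a subspace $V\subseteq\R^J$ defined over $\Q$. The coordinates are non-zero linear forms on $V$. They are pairwise non-proportional because the presentation is reduced.

1. If $|y|_p$ is large, then $\iota(y)$ is regular. Conversely, a non-empty open subset of $\KK$ contains infinitely many points of $\iota(\Q_p)$, whereas a bounded subset of $\Q_p$ has finite image.

2. Modulo the group generated by the jumps, each $s_j$ is constant outside $E_j$. This gives one inclusion. For the other, let $t\in\R$ represent a point of $E_j$. On the hyperplane $z_j=t$ of $V$ the other coordinates are non-constant. Hence this hyperplane contains a point with $z_{j'}\notin E_{j'}$ modulo $\Z$ for all $j'\ne j$. Nearby points on its two sides are regular, and their values differ by the jump of $s_j$ at $t$.

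3. Each element of $\cV(S)$ is the value of $\widetilde S$ on some open ball. The groups $\iota(p^{-W}\Z_p)$ increase and have dense union in the compact group $\KK$. So for large $W$ each of their cosets meets each of these balls.
\end{proof}

We say that $S$ is \emph{full} if $H(S)=G$. This property is preserved by adding a constant and by composing with a surjective homomorphism. Since $G$ is a $p$-group, $S$ is full if and only if its reduction $\Q_p\to G/pG$ is full.

\begin{lem}\label{lem:sum}
Let $A_1,\ldots,A_N$ be non-empty subsets of $G$ such that each $A_i-A_i$ generates $G$. If $N\ge|G|$, then $A_1+\cdots+A_N=G$.
\end{lem}

\begin{proof}
If $X\ne\emptyset$ and $|X+A_i|=|X|$, then $X$ is invariant under $A_i-A_i$, so $X=G$. Hence the partial sums grow strictly in size until they fill $G$.
\end{proof}

We write $\mathbf 1_X$ for the characteristic function of a set $X$.

\begin{lem}\label{lem:binom}
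Let $m\ge1$. There are integers $M\ge2m$ and $c_0,\ldots,c_{p^M-1}$ such that, for all $n\ge2m$ and $x\in\Z_p$,
\[
\binom{x-1}{p^n-1}\equiv\mathbf 1_{p^n\Z_p}(x)+p\sum_{w=0}^{p^M-1}c_w\,\mathbf 1_{p^{n-2m}(w+p^M\Z_p)}(x)\pmod{p^m}.
\]
\end{lem}

\begin{proof}
Call the left side $\phi_n(x)$. We have
\[
x\,\phi_n(x)=p^n\binom{x}{p^n},\qquad \phi_n(x)=(-1)^{p-1}\prod_{0<i<p^n}\Bigl(1-\frac xi\Bigr).
\]
These identities show that $\phi_n\equiv\mathbf 1_{p^n\Z_p}\pmod p$. The first gives $\phi_n(x)\equiv0\pmod{p^m}$ if $v_p(x)\le n-m$. If $v_p(x)>n-m$, the factors with $v_p(i)<n-2m$ are $1$ modulo $p^m$, and the remaining ones give $\phi_{2m}(x/p^{n-2m})$. Thus, modulo $p^m$, the function $\phi_n(x)$ equals $\phi_{2m}(x/p^{n-2m})$ on $p^{n-2m}\Z_p$ and vanishes elsewhere. Since $\phi_{2m}$ is locally constant modulo $p^m$, the lemma follows.
\end{proof}

\section{The case of a series with a full symbol}\label{sec:symbol}

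In this section $m\ge1$ is fixed and $G$ is a finite abelian group killed by $p^m$. We view $G[[T]]$ as a $\Z_p[[T]]$-module. A step function $S\colon\Q_p\to G$ is a \emph{symbol} of $h\in G[[T]]$ if there is an integer $n_0\ge1$ such that
\begin{equation}\label{eq:symbol}
a_{p^n-1}(Y^xh)=S(\kappa^x/p^n)
\end{equation}
for all sufficiently large multiples $n$ of $n_0$ and all $x$ in a fixed neighbourhood of $0$ in $\Z_p$. Our goal is the following result.

\begin{pro}\label{pro:symbol}
If $h\in G[[T]]$ has a full symbol, then every element of $G$ equals $a_k(h)$ for infinitely many $k$.
\end{pro}

Put $P=p^{m-1}$ and $\beta(x)=(-1)^{P-x}\binom Px$ for $0\le x\le P$. Raising the congruence $T^{p^e}\equiv Y^{p^e}-1\pmod p$ to the power $P$ gives
\begin{equation}\label{eq:frob}
T^{Pp^e}\equiv\sum_{x=0}^P\beta(x)\,Y^{xp^e}\pmod{p^m}.
\end{equation}
For a finite set $I$, an integer $n$, and vectors $\be\in\N^I$ and $\bx\in\{0,\ldots,P\}^I$, put
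\[
\beta(\bx)=\prod_{i\in I}\beta(x_i),\qquad y_\bx=p^{-n}\kappa^{\sum_ix_ip^{e_i}},\qquad
\Phi_S(n,\be)=\sum_\bx\beta(\bx)\,S(y_\bx).
\]

\begin{pro}\label{pro:core}
Let $S\colon\Q_p\to G$ be a full step function. Suppose that it has a reduced presentation in which all the points of all the $E_j$ have order divisible by $p$. Let $g\in G$ and $n_0\ge1$. Then there are a finite set $I$ and a sequence of pairs $(n,\be)\in n_0\N\times\N^I$ along which $\Phi_S(n,\be)=g$ and, for each $i\in I$, both $e_i$ and $n-e_i$ tend to infinity.
\end{pro}

\begin{proof}[Proof of Proposition~\ref{pro:symbol}, assuming Proposition~\ref{pro:core}]
Let $S$ be the symbol, with a reduced presentation (\ref{eq:pres}). Choose distinct large integers $k_g\ge m$, indexed by $g\in G$, and put
\[
S_g(y)=\sum_{x=1}^P\beta(x)\,S(y+x\ell p^{-k_g}),\qquad \mathbf S=(S_g)_{g\in G}\colon\Q_p\to G^G .
\]
Then $\mathbf S$ has a reduced presentation with the same $b_j$. Its $j$th exceptional set is the union of the sets $E_j-\{b_jx\ell p^{-k_g}\}$ for $1\le x\le P$ and $g\in G$. As the $k_g$ are large, all these points have order divisible by $p$.

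Modulo $p$ we have $S_g(y)\equiv S(y+P\ell p^{-k_g})$. For each $j$, the sets $E_j-\{b_jP\ell p^{-k_g}\}$ are pairwise disjoint as $g$ varies. So every jump of $s_j$, placed in any one coordinate, is a jump of the reduction of $\mathbf S$. By Lemma~\ref{lem:step}(2), $\mathbf S$ is full.

Let $g_0\in G$. We apply Proposition~\ref{pro:core} to $\mathbf S$ and the element $(g_0-g)_{g\in G}$ of $G^G$. This gives a sequence of pairs $(n,\be)$ with
\[
\Phi_{S_g}(n,\be)=g_0-g\qquad\text{for all }g\in G.
\]
For each pair, take
\[
g=\beta(0)\,\Phi_S(n,\be),\qquad k=p^n-1-Pp^{n-k_g}-P\sum_{i\in I}p^{e_i}.
\]
Then $k\to\infty$ along the sequence. Since $a_k(h)=a_{p^n-1}(T^{p^n-1-k}h)$, relations (\ref{eq:symbol}) and (\ref{eq:frob}) eventually give
\[
a_k(h)=\sum_{x=0}^P\sum_\bx\beta(x)\beta(\bx)\,S\bigl(\kappa^{xp^{n-k_g}}y_\bx\bigr).
\]
As $p^ny_\bx\to1$, the difference between $\kappa^{xp^{n-k_g}}y_\bx$ and $y_\bx+x\ell p^{-k_g}$ tends to $0$. Therefore, far enough along the sequence,
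\[
a_k(h)=\beta(0)\,\Phi_S(n,\be)+\Phi_{S_g}(n,\be)=g+(g_0-g)=g_0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:core}]
With multi-index notation and $0^0=1$, the exponential series gives
\begin{equation}\label{eq:exp}
y_\bx=\sum_{\bs\in\N^I}\bx^\bs\,\tau_\bs(n,\be),\qquad \tau_\bs(n,\be)=\frac{\ell^{|\bs|}}{\bs!}\,p^{\bs\cdot\be-n},
\end{equation}
where $\ell^{|\bs|}/\bs!\in\Z_p\setminus\{0\}$. Let $W$ be as in Lemma~\ref{lem:step}(3).

\medskip\noindent\emph{Step 1: the marked monomials.}
Fix a finite set $I_1$ with $2^{|I_1|}\ge|G|$, and put $\sigma_0=2W+P+3m$. A \emph{type} is a pair $(\sigma,I')$, where $\sigma\ge1$ is an integer and $I'\subseteq I_1$. Take a finite set of labels
\[
\cM=\cM_0\sqcup\cdots\sqcup\cM_{m-1}\sqcup\{\infty\}.
\]
Each $\cM_j$ consists of $p^{2W+P}$ labels of each type $(\sigma,I')$ with $\sigma_0\le\sigma<\sigma_0+P$. The label $\infty$ has type $(1,\emptyset)$. Let $I_2$ consist of two new elements $\mu',\mu''$ for each $\mu\in\cM$, and put $I=\{*\}\sqcup I_1\sqcup I_2$.

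To a label $\mu$ of type $(\sigma,I')$ we attach the vector $\bs_\mu\in\N^I$ with coordinates
\[
(\bs_\mu)_i=
\begin{cases}
\sigma&\text{if }i=*,\\
\mathbf 1_{I'}(i)&\text{if }i\in I_1,\\
2&\text{if }i=\mu',\\
3&\text{if }i=\mu'',\\
1&\text{if }i\in I_2\setminus\{\mu',\mu''\}.
\end{cases}
\]
Let $\bv_\mu\in\Z^I$ have coordinates $1$ at $\mu''$, $-1$ at $\mu'$ and $0$ elsewhere. Then
\begin{equation}\label{eq:dual}
\bs_\mu\cdot\bv_\mu=1,\qquad \bs_\nu\cdot\bv_\mu=0\quad(\nu\ne\mu).
\end{equation}

We claim that there are a positive multiple $n_1$ of $n_0$ and a vector $\bw\in\Z_{>0}^I$ such that
\begin{equation}\label{eq:line}
\{\bs\in\N^I:\bs\cdot\bw=n_1\}=\{\bs_\mu:\mu\in\cM\}.
\end{equation}
Consider the affine space $\mathcal H=\{\bw\in\Q^I:\bs_\mu\cdot\bw=1\text{ for all }\mu\}$. It contains a point with positive coordinates. To find one, start from the vector equal to $1$ outside $I_2$ and to a large constant on $I_2$. Subtract $(\sigma+|I'|)\bv_\mu$ for each label $\mu$, where $(\sigma,I')$ is its type. All the products $\bs_\mu\cdot\bw$ are now equal, and we rescale.

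Suppose that $\bs\in\N^I$ satisfies $\bs\cdot\bw=1$ on all of $\mathcal H$. Then $\bs=\sum c_\mu\bs_\mu$ with $\sum c_\mu=1$. Its coordinates at $\mu'$ and $\mu''$ are $1+c_\mu$ and $1+2c_\mu$. Hence each $c_\mu$ is a non-negative integer, and $\bs$ is one of the $\bs_\mu$. So any other $\bs$ cuts out a proper, possibly empty, affine subspace of $\mathcal H$. Only finitely many of these subspaces meet a small neighbourhood of a positive point. Choosing a positive point outside them and clearing denominators, we obtain (\ref{eq:line}). Note that $w_i<n_1$ for every $i$, because $i$ lies in the support of some $\bs_\mu$.

\medskip\noindent\emph{Step 2: the sizes of the marked terms.}
For $\be^0\in\Z^I$, the number
\[
\tau_\mu=\tau_{\bs_\mu}(Nn_1,\,N\bw+\be^0)
\]
does not depend on the integer $N$. By (\ref{eq:dual}), we can prescribe all the valuations $v_p(\tau_\mu)$ by choosing $\be^0$. For $\mu\in\cM_j$ of type $(\sigma,I')$ we require
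\begin{equation}\label{eq:val}
v_p(\tau_\mu)=-W-P-(m-1)|\bs_\mu|+\sigma j.
\end{equation}
For $\cB\subseteq\cM\setminus\{\infty\}$ put
\[
u_\bx(\cB)=\sum_{\mu\in\cB\cup\{\infty\}}\bx^{\bs_\mu}\tau_\mu .
\]
If $x_i=0$ for some $i\in\{*\}\cup I_2$, then $u_\bx(\cB)=0$. Otherwise $\bx^{\bs_\infty}\ne0$. We can therefore take $|\tau_\infty|_p$ so large that the following holds for all $\bx$ and $\cB$:
\begin{equation}\label{eq:alt}
\parbox{0.8\textwidth}{either $u_\bx(\cB)=0$, or for each $j\le J$ the number $|b_ju_\bx(\cB)|_p$ exceeds the order of every point of $E_j$.}
\end{equation}

\medskip\noindent\emph{Step 3: recurrence of the unmarked terms.}
Let $\cS$ be the finite set of $\bs\in\N^I$ for which $\lambda_\bs=n_1-\bs\cdot\bw$ is positive. Put $\Lambda=\prod_{\bs\in\cS}\lambda_\bs$ and $N_0=\Lambda n_1$. In the compact group $\KK^\cS$ consider the points
\[
z(N)=\bigl(\iota(\tau_\bs(Nn_1,\,N\bw+\be^0))\bigr)_{\bs\in\cS},
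\]
and let $U$ multiply the coordinate of index $\bs$ by $p^{\lambda_\bs}$. Then $Uz(N)=z(N-1)$. So the set $X$ of cluster points of $z(N)$, as $N\to\infty$, is non-empty, compact and stable under $U$. By Proposition~\ref{pro:rec} there are $z=(z_\bs)\in X$ and a sequence $t\to\infty$ along which
\begin{equation}\label{eq:rec}
U^{at}z\to z\qquad(1\le a\le2N_0).
\end{equation}

Put $Z_\bx=\sum_{\bs\in\cS}\bx^\bs z_\bs\in\KK$. Taking $a=\Lambda/\lambda_\bs$ in (\ref{eq:rec}) gives $p^{\Lambda t}z_\bs\to z_\bs$ for each $\bs$, and hence $p^{\Lambda t}Z_\bx\to Z_\bx$. It follows that every coordinate of $Z_\bx$ of finite order has order prime to $p$.

We deduce that all the points $Z_\bx+\iota(u_\bx(\cB))$ are regular. Indeed, suppose that the $j$th coordinate of such a point lies in $E_j$. Then the $j$th coordinate of $Z_\bx$ has finite order, which is prime to $p$. So $\{b_ju_\bx(\cB)\}$ is the $p$-primary part of a point of $E_j$. The first alternative of (\ref{eq:alt}) then contradicts the hypothesis on $E_j$, and the second is impossible. Define
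\[
F(\cB)=\sum_\bx\beta(\bx)\,\widetilde S\bigl(Z_\bx+\iota(u_\bx(\cB))\bigr).
\]

\medskip\noindent\emph{Step 4: every $F(\cB)$ is a value of $\Phi_S$.}
Fix $\cB$ and let $\bv$ be the sum of the $\bv_\mu$ with $\mu\notin\cB\cup\{\infty\}$. For $t$ in the sequence of (\ref{eq:rec}), put
\[
n=(N-N_0t)\,n_1,\qquad \be=(N-N_0t)\,\bw+\be^0+\Lambda t\,\bv .
\]
We first fix a large $t$, and then let $N\to\infty$ along a sequence for which $z(N)\to z$. Then $n_0$ divides $n$, and both $e_i$ and $n-e_i$ tend to infinity. There are three kinds of terms in (\ref{eq:exp}).

If $\bs\in\cS$, then
\[
\tau_\bs(n,\be)=p^{a\lambda_\bs t}\,\tau_\bs(Nn_1,\,N\bw+\be^0),\qquad a=N_0+\frac{\Lambda}{\lambda_\bs}\,\bs\cdot\bv .
\]
Since $|\bs\cdot\bv|\le|\bs|<n_1$, the integer $a$ lies between $1$ and $2N_0$. Thus $\iota(\tau_\bs(n,\be))$ is a coordinate of $U^{at}z(N)$. By (\ref{eq:rec}) and the continuity of $U^{at}$, it is as close to $z_\bs$ as we wish.

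If $\bs\cdot\bw=n_1$, then $\bs=\bs_\mu$ for some $\mu$. By (\ref{eq:dual}), $\tau_\bs(n,\be)$ equals $\tau_\mu$ if $\mu\in\cB\cup\{\infty\}$, and $p^{\Lambda t}\tau_\mu$ otherwise. In the second case it lies in $p^W\Z_p$, because $t$ is large.

Finally suppose that $\bs\cdot\bw\ge n_1+1$. Write $N'=N-N_0t$. There is a constant $c$, independent of $N$, such that $e_i\ge(N'-c)w_i$ for all $i$. For large $N$ we get
\[
\bs\cdot\be-n\ge N'-c(n_1+1).
\]
So all the terms of this kind lie in $p^W\Z_p$ once $N$ is large.

Consequently $\iota(y_\bx)$ is as close as we wish to the regular point $Z_\bx+\iota(u_\bx(\cB))$, for every $\bx$. Hence $\Phi_S(n,\be)=F(\cB)$ for all large $N$ in our sequence.

\medskip\noindent\emph{Step 5: $F$ takes the value $g$.}
Put $\wt(x)=v_p(\beta(x))$. Then $\wt(0)=0$, and $\wt(x)=m-1-v_p(x)$ for $1\le x\le P$. Put $\wt(\bx)=\sum_i\wt(x_i)=v_p(\beta(\bx))$. For $0\le j<m$, let $\cX_j$ be the set of $\bx$ such that
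\[
v_p(x_*)=m-1-j,\qquad x_i\in\{0,P\}\ \ (i\in I_1),\qquad x_i=P\ \ (i\in I_2).
\]
Its elements satisfy $\wt(\bx)=j$, and $|\cX_j|\ge2^{|I_1|}\ge|G|$. We need two facts.
\begin{enumerate}
\item[(a)] If $\mu\in\cM_j$, $\wt(\bx)\le j$ and $\bx\notin\cX_j$, then $\bx^{\bs_\mu}\tau_\mu\in p^W\Z_p$.
\item[(b)] Every function $\cX_j\to p^{-W}\Z_p/p^W\Z_p$ has the form $\bx\mapsto\sum_{\mu\in\cB'}\bx^{\bs_\mu}\tau_\mu$ for some $\cB'\subseteq\cM_j$.
\end{enumerate}

To prove (a), let $\mu$ have type $(\sigma,I')$ and assume that $\bx^{\bs_\mu}\ne0$. By (\ref{eq:val}),
\[
v_p(\bx^{\bs_\mu}\tau_\mu)=-W-P+\sigma\,(j-\wt(x_*))-\sum_{i\ne*}(\bs_\mu)_i\wt(x_i).
\]
If $\wt(x_*)=j$, then all the other coordinates lie in $\{0,P\}$, and $\bx^{\bs_\mu}\ne0$ forces $\bx\in\cX_j$. So $\wt(x_*)<j$, and the valuation is at least $-W-P+\sigma_0-3j\ge W$.

To prove (b), let $\bx\in\cX_j$ and write $x_*=p^{m-1-j}x'$. Here $x'\in\{1,\ldots,P\}$ is prime to $p$. For $\mu\in\cM_j$ of type $(\sigma,I')$, relation (\ref{eq:val}) gives
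\[
\bx^{\bs_\mu}\tau_\mu=p^{-W-P}\,\varepsilon_\mu\,(x')^{\sigma}\prod_{i\in I'}\frac{x_i}P,
\]
with a unit $\varepsilon_\mu$ independent of $\bx$. By Lemma~\ref{lem:sum}, applied to the sets $\{0,\varepsilon_\mu\}$, the subset sums of the units of one type cover $\Z/p^{2W+P}\Z$. So, modulo $p^W$, we obtain all the functions
\[
p^{-W-P}\,(x')^{\sigma_0}\,\Pi\bigl(x',(x_i/P)_{i\in I_1}\bigr),
\]
where $\Pi$ is a polynomial over $\Z_p$ of degree less than $P$ in the first variable and at most $1$ in each of the others. By Lagrange interpolation, every function $\{1,\ldots,P\}\times\{0,1\}^{I_1}\to P!\,\Z_p$ is given by such a polynomial. Since $p^P\Z_p\subseteq P!\,\Z_p$ and $x'$ is a unit, (b) follows.

We now construct $\cB$ by induction. Suppose that $\cB\subseteq\cM_0\cup\cdots\cup\cM_{j-1}$ satisfies $F(\cB)\equiv g\pmod{p^jG}$. For $j=0$ the empty set does so. Add to $\cB$ a subset $\cB'$ of $\cM_j$, and work modulo $p^{j+1}G$. The terms of $F$ with $\wt(\bx)>j$ vanish. By (a), those with $\wt(\bx)\le j$ and $\bx\notin\cX_j$ do not depend on $\cB'$.

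By (b) and Lemma~\ref{lem:step}(3), a suitable $\cB'$ gives the factors
\[
\widetilde S\bigl(Z_\bx+\iota(u_\bx(\cB\cup\cB'))\bigr)\qquad(\bx\in\cX_j)
\]
any prescribed values in $\cV(S)$. Each of their coefficients $\beta(\bx)$ is $p^j$ times a unit. As $S$ is full and $|\cX_j|\ge|G|$, Lemma~\ref{lem:sum} shows that the sum of these terms, which always lies in $p^jG$, can be made any element of $p^jG$. We can therefore arrange that $F(\cB\cup\cB')\equiv g\pmod{p^{j+1}G}$. After $m$ steps we have $F(\cB)=g$, and Step 4 completes the proof.
\end{proof}

\section{The case of the Iwasawa series}\label{sec:iwasawa}

In this section we prove the results of Section~\ref{sec:intro}. We keep the hypothesis of Theorem~\ref{teo:2} on the characters and fix $m\ge1$.

The ring $R$ is finite over $\Z_p$, so it is a product of local rings. Its maximal ideals are the kernels of the $r$ coordinate maps reduced modulo $\pi$. Two of these kernels coincide exactly when the characters are conjugate modulo $\pi$. Thus the local factors of $R$ correspond to the conjugacy classes, and $d_i$ is constant on each factor. Under the hypothesis of Theorem~\ref{teo:1} we get $R=\prod_i\Z_p[\theta_i]$. So Theorem~\ref{teo:1} follows from Theorem~\ref{teo:2} with $C=\{0\}$.

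Let $\Delta$ be the group of roots of unity in $\Z_p$ and let $\Delta^+$ be a set of representatives of $\Delta/\{\pm1\}$. For $a\in\Z$ and $\eta\in\Delta$ put
\[
\bchi(a)=(\chi_i(a))_i,\qquad \brho(\eta)=(\eta^{\delta_i})_i .
\]
Here $\chi_i(a)=0$ if $(a,d_i)>1$, and $\chi_i$ is identically $1$ if $d_i=1$. By the Chinese remainder theorem, applied on each local factor, these vectors lie in $R$. The $\brho(\eta)$ and the $\bchi(a)$ with $(a,D)=1$ generate $R$ as a $\Z_p$-algebra. Since the $\theta_i$ are even, $\brho(-1)\bchi(-1)=-1$.

Define a step function $\Sigma\colon\TT\to R/p^mR$ by
\[
\Sigma(t)=\sum_{0<a\le p^mDt}\bchi(-a)\qquad(0\le t<1).
\]
Its jump at $a/(p^mD)$ is $\bchi(-a)$ for every $a\in\Z$, and it has no other jumps. For $a=0$ this uses that the sum of $\bchi$ over $p^m$ periods lies in $p^mR$. For $y\in\Q_p$ put
\[
B(y)=\sum_{\eta\in\Delta^+}\brho(\eta)\,\Sigma\Bigl(\Bigl\{\frac{\eta y}{qp^mD}\Bigr\}\Bigr).
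\]

Let $\bg=(Y-\kappa)\bff$. It has integral coefficients even if some $\theta_i$ is trivial. So we can write $\bg=\int_{\Z_p}Y^{-x}\,d\nu(x)$ for a vector-valued measure $\nu$. Put $\nu_n(x)=\nu(x+p^n\Z_p)$.

\begin{lem}\label{lem:measure}
The measure $\nu$ takes values in $R$, so that $\bg\in R[[T]]$. There is a constant $\gamma\in R$ such that, for all $n\ge0$ and $x\in\Z_p$,
\[
\nu_n(x)\equiv\bchi(p)^n\,S_0(\kappa^x/p^n)\pmod{p^mR},
\]
where $S_0(y)=\bchi(q)\bigl(B(\kappa y)-\kappa B(y)+\gamma\bigr)$.
\end{lem}

\begin{proof}
Consider one character $\theta=\chi\omega^{\delta+1}$, with $\chi$ of conductor $d$, and put $Q=qp^n$. The construction by Stickelberger elements \cite[\S7.2]{Wa} gives, for $\zeta^{p^n}=1$,
\[
f(\zeta-1,\theta)=-\sum_{0<a<dQ,\ p\nmid a}\frac a{dQ}\,\chi(a)\,\omega(a)^\delta\,\zeta^{-\log_p(a)/\ell}.
\]
(The generator used there is $1+qd$; the formula is unaffected by a change of generator.) Pairing $a$ with $dQ-a$, we get $\frac12f(\zeta-1,\theta)=\sum_{x\bmod p^n}\xi(x)\zeta^{-x}$, where
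\[
\xi(x)=\sum_{\eta\in\Delta^+}\eta^\delta\sum_{\substack{0<a<dQ\\ a\equiv\eta\kappa^x\ (Q)}}\chi(a)\Bigl(\frac12-\frac a{dQ}\Bigr).
\]
Hence the component of $\nu_n(x)$ belonging to $\theta$ is $\xi(x+1)-\kappa\,\xi(x)$.

Put $w=\eta\kappa^x/Q$. In the inner sum, the numbers $a/(dQ)$ are the representatives in $[0,1)$ of $\{w/d\}+b/d$ for $0\le b<d$, and $a\equiv bQ\pmod d$. So the inner sum equals
\[
\begin{cases}
\displaystyle\chi(Q)\Bigl(\sum_{0<b\le d\{w/d\}}\chi(-b)-\frac1d\sum_{b=0}^{d-1}b\,\chi(b)\Bigr)&\text{if }d>1,\\[3ex]
(w-\{w\})-w+\frac12&\text{if }d=1.
\end{cases}
\]
Let $t=\{w/(p^mD)\}$. If $d>1$, then $p^mDt-d\{w/d\}\in d\Z$, so the first sum over $b$ equals $\sum_{0<b\le p^mDt}\chi(-b)$. If $d=1$, we use that $p^mDt\equiv w\pmod{p^m\Z_p}$ and that the real fractional part of $p^mDt$ is $\{w\}$. This gives $w-\{w\}\equiv\lfloor p^mDt\rfloor\pmod{p^m}$. In both cases we find the corresponding component of $\Sigma(t)$.

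In $\xi(x+1)-\kappa\,\xi(x)$ the terms $-w$ cancel. The constant terms are multiplied by $1-\kappa$, so they become integral even for $p=2$. Since $d$ is constant on each local factor of $R$, the computation holds on that factor with $\bchi$ and $\brho(\eta)$ in place of $\chi$ and $\eta^\delta$. The lemma follows.
\end{proof}

The last step of the next proof, the choice of a largest integer multiplier, follows \cite{An} and \cite{AR}.

\begin{lem}\label{lem:full}
For every non-empty finite set $C\subset\Z_p$, the step function $y\mapsto(B(\kappa^cy))_{c\in C}$, with values in $G=(R/p^mR)^C$, is full.
\end{lem}

\begin{proof}
Call this function $S$ and put $H=H(S)$. Let $(\epsilon_c)_{c\in C}$ be the standard basis of $G$. Group the pairs $(\eta,c)\in\Delta^+\times C$ according to the class of $\eta\kappa^c$ modulo $\Q^\ast$. Within one class write $\eta\kappa^c/(qp^mD)=N_{\eta,c}\,b$, with $b\in\Q_p^\ast$ and non-zero integers $N_{\eta,c}$. These integers have distinct absolute values, since the numbers $\eta\kappa^c$ are distinct up to sign.

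We obtain a reduced presentation of $S$ in which this class contributes the function $\sum\brho(\eta)\Sigma(N_{\eta,c}t)\epsilon_c$. Its jump at $t$ is
\begin{equation}\label{eq:jump}
\sum_{(\eta,c)}\operatorname{sgn}(N_{\eta,c})\,\brho(\eta)\,\bchi(-p^mDN_{\eta,c}t)\,\epsilon_c,
\end{equation}
where the sum is over the pairs of the class with $p^mDN_{\eta,c}t\in\Z$. By Lemma~\ref{lem:step}(2), these elements, for all the classes, generate $H$.

We first show that $H$ is an $R$-module. Every element of $(\Z/D\Z)^\ast$ has a representative $a$ prime to the order of a given $t\in\Q/\Z$. Replacing $t$ by $at$ multiplies (\ref{eq:jump}) by $\bchi(a)$. So $H$ is stable under these $\bchi(a)$. Next, $\brho(-1)\Sigma(-t)$ and $\Sigma(t)$ have the same jumps, so they differ by a constant outside a finite set. Hence, for $\eta\in\Delta$, the function $\brho(\eta)S(\eta y)-S(y)$ is constant for large $|y|_p$. It follows that $\brho(\eta)H=H$.

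Suppose that $H\ne G$. Then there are a maximal ideal $\mathfrak m$ of $R$ and a non-zero $R$-linear map $\lambda\colon G\to R/\mathfrak m$ vanishing on $H$. Take a class containing a pair with $\lambda(\epsilon_c)\ne0$. Among such pairs in this class, choose the one for which $|N_{\eta,c}|$ is largest. At $t=1/(p^mDN_{\eta,c})$, no other pair contributes to the image of (\ref{eq:jump}) under $\lambda$. This image is therefore $\pm\brho(\eta)\bchi(-1)\lambda(\epsilon_c)\ne0$, a contradiction.
\end{proof}

\begin{lem}\label{lem:hassymbol}
For every non-empty finite set $C\subset\Z_p$, the image of $(Y^c\bg)_{c\in C}$ in $(R/p^mR)^C[[T]]$ has a full symbol.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:binom} we have, modulo $p^mR$ and for $n\ge2m$,
\begin{align*}
a_{p^n-1}(Y^{x+c}\bg)&=\int_{\Z_p}\binom{x+c-x'}{p^n-1}\,d\nu(x')\\
&\equiv\nu_n(x+c+1)+p\sum_wc_w\,\nu_{n-2m+M}(x+c+1-p^{n-2m}w).
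\end{align*}
Let $n$ be a multiple of $n_0=\varphi(D)$, so that $\bchi(p)^n=1$, and put $y=\kappa^x/p^n$. As $n\to\infty$ and $x\to0$,
\[
\frac{\kappa^{x-p^{n-2m}w}}{p^{n-2m+M}}-\frac{p^{2m}y-w\ell}{p^M}\longrightarrow0 .
\]
By Lemma~\ref{lem:measure}, a symbol of $Y^c\bg$ modulo $p^m$ is therefore
\[
S_0(\kappa^{c+1}y)+p\,\bchi(p)^{M-2m}\sum_wc_w\,S_0\Bigl(\kappa^{c+1}\,\frac{p^{2m}y-w\ell}{p^M}\Bigr).
\]
Modulo $p$ this equals $\bchi(q)\bigl(B(\kappa^{c+2}y)-B(\kappa^{c+1}y)+\gamma\bigr)$. Let $C'=(C+1)\cup(C+2)$. The map
\[
(R/pR)^{C'}\to(R/pR)^C,\qquad (x_{c})_{c\in C'}\mapsto\bigl(\bchi(q)(x_{c+2}-x_{c+1})\bigr)_{c\in C}
\]
is surjective: in each class modulo $\Z$, one solves for the $x_{c+2}$ in increasing order. So Lemma~\ref{lem:full}, applied to $C'$, shows that the symbol is full.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:2}]
Dividing $Y^c\bg$ by $T-(\kappa-1)$ and removing the polar part, we get
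\begin{equation}\label{eq:divide}
a_k(Y^c\bff)=\sum_{i\ge0}(\kappa-1)^i\,a_{k+1+i}(Y^c\bg).
\end{equation}
This lies in $R$ by Lemma~\ref{lem:measure}.

Put $L'=L+m$. The numbers $c+j$, for $c\in C$ and $0\le j<L'$, are distinct. By Lemma~\ref{lem:hassymbol} and Proposition~\ref{pro:symbol}, the family $(a_k(Y^{c+j}\bg))_{c,j}$ takes every value modulo $p^mR$ for infinitely many $k$. The $Y^j$ and the $T^j$ with $0\le j<L'$ are two bases of the same $\Z$-module. So the same is true of the family $a_k(T^jY^c\bg)=a_{k-j}(Y^c\bg)$.

Set $\alpha_{c,j}=0$ for $j\ge L$. We have shown that there are infinitely many $k$ with
\[
a_{k+1+j}(Y^c\bg)\equiv\alpha_{c,j}-(\kappa-1)\alpha_{c,j+1}\pmod{p^mR}\qquad(c\in C,\ 0\le j<L').
\]
Since $(\kappa-1)^m\equiv0\pmod{p^m}$, the sum (\ref{eq:divide}) for $a_{k+j}(Y^c\bff)$ telescopes to $\alpha_{c,j}$ modulo $p^mR$ for $0\le j<L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
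Write $g_i=\sum_{c\in C}\sum_{j=0}^e\lambda_{i,c,j}T^jY^c$, where the elements of $C$ are distinct modulo $\Z$. Put $\mathbf a_k=(a_k(Y^c\bff))_{c\in C}\in R^C$. For $k\ge e$ we have
\[
a_k(h)=\sum_{j=0}^e\Lambda_j(\mathbf a_{k-j}),\qquad\text{where }\Lambda_j\bigl((x_{i,c})\bigr)=\sum_{i,c}\lambda_{i,c,j}\,\overline{x_{i,c}}.
\]
If some $\theta_i$ is trivial, then $h$ is a Laurent series and this remains true by (\ref{eq:divide}).

The reductions of the $\theta_i$ are distinct characters, so they are linearly independent. Hence some $\Lambda_j$ is non-zero on $R^C$, and then it takes at least $p$ values. Let $j_0$ be the least such $j$. By Theorem~\ref{teo:2}, every finite sequence of vectors occurs modulo $p$ among the $\mathbf a_k$. Whatever the earlier vectors are, the choice of $\mathbf a_{k-j_0}$ gives at least $p$ possibilities for $a_k(h)$. So $h$ has at least $p^L$ blocks of length $L$.

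The coefficients of $h$ lie in a finite field. An algebraic series over a finite field has only $O(L)$ blocks of length $L$, by the theorems of Christol and Cobham \cite[Theorem 12.2.5 and \S10.3]{AS}. The same bound holds for a pseudo-polynomial. Indeed, by Lucas' theorem, every block of $Y^c$ of length $p^n$ starting at a multiple of $p^n$ is an $\F_p$-multiple of the first one. So a given pseudo-polynomial has boundedly many such blocks, uniformly in $n$, and every block of length at most $p^n$ lies in two consecutive ones. Thus $h$ is neither algebraic nor in $A$.

Finally, after clearing denominators, a non-trivial linear relation over $\Omega$ among $1$ and the $\overline{\frac12f(T,\theta_i)}$ would give such a series $h$ lying in $A$.
\end{proof}

\end{document}
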